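\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\IN}{\operatorname{in}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ass}{\operatorname{Ass}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\height}{\operatorname{ht}}
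\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Tor}{\operatorname{Tor}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[]{Polynomial Stillman bounds for radical ideals and a question of Huneke}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I$ be an ideal generated by $\mu$ forms of degree at most $D$ in a polynomial ring $S$ over an arbitrary field. We prove that $\pd(S/I)\leq \mu^{2^{C+D}}$ if the syzygies of $I$ are generated in degree at most $C$, which answers a question of Huneke. With no assumption on the syzygies, we prove that $\pd(S/I)\leq (3\mu)^{2^{D-1}}$ if $I$ is radical or, more generally, has no embedded primes. Both bounds are polynomial in $\mu$. We show that in both cases the degree of the polynomial must grow exponentially, in the second case already for prime ideals. The main tool is an effective factorization of the algebra generated by a set of forms through a polynomial ring in few variables.
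\end{abstract}

\maketitle

\section{Introduction}

Let $S=k[x_1,\ldots,x_N]$ be a standard graded polynomial ring over a field $k$, and suppose that the ideal $I\subseteq S$ is generated by $\mu$ forms of degree at most $D$. Ananyan and Hochster \cite{AH} settled Stillman's conjecture by bounding $\pd(S/I)$ with a function of $\mu$ and $D$ alone. The explicit versions of their theorem are very large. For quadrics the bound is $2^{\mu+1}(\mu-2)+4$ \cite{AH2}, and the general bound of Caviglia, Liang and Meng \cite{CLM} is written with $D^2+D-2$ Knuth arrows. Ananyan and Hochster conjectured a bound of the form $c_D\mu^D$ \cite[Conjecture 11.4]{AH2}. Bounds polynomial in $\mu$ have been proved for special classes, such as quadratic ideals of height two or three \cite{HMMS,GMM}.

The purpose of this article is to prove bounds which are polynomial in $\mu$ under two mild hypotheses, one on the syzygies of $I$ and one on its associated primes, and to determine how the degree of the polynomial has to grow.

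Our starting point is the work of Caviglia and De Stefani \cite{CDS}, who obtain doubly exponential bounds from partial information on the resolution. Write $t_i(S/I)$ for the top degree of $\Tor_i^S(S/I,k)$. A question of Huneke, recorded in \cite{CDS}, asks for a reasonable bound on $\pd(S/I)$ in terms of $\mu$, $D$ and $t_2(S/I)$. In \cite[Theorem 3.7]{CDS} it is shown that $\pd(S/I)\leq\mu^{2^{\max\{C,D\}-1}}$ if $t_2\leq C$ holds for the quotient of $S/I$ by $\depth(S/I)+1$ general linear forms. The last of these forms is a zerodivisor, so the hypothesis is not one on the resolution of $S/I$, and the question was left open. Our first result answers it.

\begin{theoremx} (see Theorem \ref{thm huneke}) \label{THM A}
Let $I\subseteq S$ be generated by $\mu$ forms of degree at most $D$. If $t_2(S/I)\leq C$, then
\[
\pd(S/I)\leq \mu^{2^{C+D}}.
\]
\end{theoremx}

For the ideals of reduced schemes we need no information on the resolution at all.

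\begin{theoremx} (see Theorem \ref{thm gap} and Corollary \ref{cor radical}) \label{THM B}
Let $I\subseteq S$ be generated by $\mu$ forms of degree at most $D$. If $I$ has no embedded primes, for instance if it is prime, radical or unmixed, then
\[
\pd(S/I)\leq (3\mu)^{2^{D-1}}.
\]
\end{theoremx}

Thus a radical ideal generated by $\mu$ quadrics has $\pd(S/I)\leq 9\mu^2$, and one generated by $\mu$ cubics has $\pd(S/I)\leq 81\mu^4$. To our knowledge, the only earlier bounds in terms of $\mu$ and $D$ that apply to all prime ideals are the general ones recalled above.

The result in Section \ref{Section upper} is more general than Theorem \ref{THM B}. It applies to modules, and it only excludes associated primes whose height lies in a specified interval. It gives a polynomial bound for arbitrary ideals once the number of embedded primes is fixed (Corollary \ref{cor embedded}). It also gives the bound $h^{2^{2D+1}}$ for unmixed radical ideals of height $h$ (Corollary \ref{cor height}). Theorems \ref{THM A} and \ref{THM B} both yield bounds on the Castelnuovo-Mumford regularity (Corollary \ref{cor reg}).

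Next, we show that the two estimates have the correct shape.

\begin{theoremx} (see Theorem \ref{thm lower}) \label{THM C}
Fix a field $k$ and an integer $D\geq 2$. For all sufficiently large $\mu$ there is a homogeneous prime ideal $I$ in a polynomial ring $S$ over $k$, generated by at most $\mu$ forms of degree at most $D$, such that
\[
\pd(S/I)\geq \mu^{2^{D/210-6}}.
\]
The same statement holds with the condition $t_2(S/I)\leq D$ in place of primality.
\end{theoremx}

Consequently, for large $\mu$ the optimal Stillman bound for prime ideals is $\mu^{2^{\Theta(D)}}$. For prime ideals, then, the polynomial growth conjectured by Ananyan and Hochster holds, but the conjectured exponent $D$ does not. We have not tried to optimize the constant $210$.

We now describe the method. The proof in \cite{AH} places the algebra $A$ generated by the given forms inside a subalgebra $R\subseteq S$ generated by a regular sequence. Then $S$ is flat over $R$, and every resolution over $R$ stays exact over $S$. We drop the requirement that $R\to S$ be flat, or even injective, and this allows $R$ to be small.

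\begin{theoremx} (see Theorem \ref{thm factor}) \label{THM D}
Assume that $k$ is algebraically closed, and let $A\subseteq S$ be a subalgebra generated by $\mu\geq2$ forms of degree at most $D$. In characteristic zero, the inclusion $A\subseteq S$ factors through a polynomial ring $R$ in at most $(3\mu)^{2^{D-1}}$ variables. In characteristic $p>0$, the same holds for the inclusion $A\subseteq S^{1/q}$, for some power $q$ of $p$.
\end{theoremx}

As a substitute for flatness we use the rigidity of $\Tor$ over $R$, in the spirit of Auslander \cite{Aus}. It reduces the exactness of one particular resolution to the vanishing of a single $\Tor_1$, and the hypotheses of Theorems \ref{THM A} and \ref{THM B} provide this vanishing.

The closest precedent we know for Theorem \ref{THM D} is the weak regularity lemma of Moshkovitz and Woodruff \cite{MW}, over finite fields of characteristic larger than $D$. They also gain a bound of this shape by lowering the degree of all the top degree forms at once. Lampert and Ziegler \cite{LZ} obtain polynomial bounds for a regularization which places the forms in an ideal rather than in an algebra. The use of derivatives to eliminate generators of top degree appears in \cite{Draisma,ESS}.

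\section{Preliminaries}

In what follows $k$ is a field, $S=k[x_1,\ldots,x_N]$ has the standard grading, ideals are proper, and $\mu$, $C$ and $D$ are positive integers. For a graded module $M$ we write $M[a]$ for the shift with $M[a]_j=M_{a+j}$, and for a graded algebra $A$ we write $A_+$ for the ideal of elements of positive degree. Extending $k$ to its algebraic closure changes neither the graded Betti numbers of a finitely generated graded $S$-module nor the set of heights of its associated primes.

The letter $q$ always denotes a power of the characteristic, with $q=1$ in characteristic zero. If $k$ is perfect, then $A\mapsto A^{1/q}$ is a functor on $k$-algebras that are domains, and it sends a polynomial ring to a polynomial ring in the same number of variables.

\begin{remark} \label{rem groebner}
If $I$ is generated by $\mu$ forms then, for any monomial order, $\IN(I)$ has at most $\mu^{2^{C-1}}$ minimal generators of degree at most $C$ \cite[Remark 2.1]{CDS}. Indeed, run Buchberger's algorithm degree by degree. Passing from one degree to the next turns a list of $s$ polynomials into a list of at most $s+\binom s2\leq s^2$.
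\end{remark}

\begin{remark} \label{rem taylor}
Suppose that $I$ is homogeneous and that $\IN(I)$ is generated by $s$ monomials of degree at most $\delta$. The Taylor resolution and upper semi-continuity give $\beta_1(S/I)\leq s$, $\beta_2(S/I)\leq\binom s2$, $t_1(S/I)\leq\delta$ and $t_2(S/I)\leq 2\delta$.
\end{remark}

\begin{remark} \label{rem cone}
Let $Y_2\to Y_1\to Y_0\to M\to0$ be an exact sequence of graded modules, and let $F^{(i)}_\bullet$ be a graded free resolution of $Y_i$. Then $M$ has a graded free resolution which begins with
\[
F^{(0)}_2\oplus F^{(1)}_1\oplus F^{(2)}_0\longrightarrow F^{(0)}_1\oplus F^{(1)}_0\longrightarrow F^{(0)}_0 .
\]
To see this, note that $K=\coker(Y_2\to Y_1)$ has a presentation $F_1^{(1)}\oplus F_0^{(2)}\to F_0^{(1)}$, and take the mapping cone associated to $K\hookrightarrow Y_0$.
\end{remark}

The form of rigidity that we need is due to Eisenbud, Herrmann and Vogel \cite{EHV}. We include its short proof.

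\begin{lemma} \label{lemma EHV}
Let $U$ be a Noetherian ring, $L$ a finitely generated $U$-module, and $\mathbf w=w_1,\ldots,w_\ell$ a sequence in $U$. If the Koszul homology $H_1(\mathbf w;L)$ vanishes at every associated prime of $L/\mathbf wL$, then $H_i(\mathbf w;L)=0$ for all $i>0$.
\end{lemma}
\begin{proof}
We use \cite[Theorems 16.2, 16.3 and 16.5]{Mat}. Let $K$ be the kernel of the natural surjection $(L/\mathbf wL)[X_1,\ldots,X_\ell]\to\operatorname{gr}_{(\mathbf w)}(L)$. If $\p\in\Ass(L/\mathbf wL)$, then $\mathbf w$ is $L_\p$-regular, so $K_\p=0$. As a $U$-module, $K$ lies in a direct sum of copies of $L/\mathbf wL$, so $\Ass_U(K)\subseteq\Ass(L/\mathbf wL)$. Hence $K=0$. It follows that $\mathbf w$ is quasi-regular, and thus regular, on $L_\q$ for every $\q\in\Supp(L/\mathbf wL)$. At all other primes the Koszul homology vanishes trivially.
\end{proof}

We also recall the acyclicity lemma of Peskine and Szpiro \cite[Lemme 1.8]{PS}.

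\begin{lemma} \label{lemma acyclic}
Let $0\to F_s\to\cdots\to F_0$ be a complex of finite free modules over a Noetherian local ring of depth at least $s$. If $H_i(F_\bullet)$ has finite length for all $i>0$, then $H_i(F_\bullet)=0$ for all $i>0$.
\end{lemma}

The last fact is only needed in positive characteristic.

\begin{lemma} \label{lemma radicial}
Let $k$ be algebraically closed of characteristic $p>0$, and let $A'\subseteq A''$ be finitely generated graded subalgebras of $S$. Assume that any two $k$-algebra maps $A''\to k$ which agree on $A'$ are equal. Then $(A'')^q\subseteq A'$ for some $q$.
\end{lemma}
\begin{proof}
The only maximal ideal of $A''$ containing $A'_+$ is $A''_+$. By the graded Nakayama lemma $A''$ is finite over $A'$, so $\Spec A''\to\Spec A'$ is finite and surjective. Its diagonal is a closed immersion whose image contains all closed points, so the diagonal is surjective. The map is therefore a universal homeomorphism. If an inclusion of $\mathbb F_p$-algebras induces a universal homeomorphism, then each element of the larger ring has a $p^e$-th power in the smaller one for some $e$ \cite[Tag 0CNF]{Stacks}. We apply this to a finite set of generators of $A''$.
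\end{proof}

\section{Factorizations through polynomial rings}

In this section $k$ is algebraically closed and $T=k[y_1,\ldots,y_\nu]$ is standard graded. Given $h\in T$ and $\xi\in k^\nu$, we call the homogeneous components of $h(\xi+y)$ the \emph{Taylor components of $h$ at $\xi$}. If $h$ is a form of degree $e$, then its Taylor component of degree $e$ is $h$ itself, and those of higher degree are zero.

The key step says that, after splitting off some free variables, all the generators of top degree can be replaced by a small number of forms of lower degree.

\begin{proposition} \label{prop lower degree}
Let $f_1,\ldots,f_n\in T$ be forms of degree $d\geq 2$, and let $g_1,\ldots,g_s\in T$ be forms of positive degree less than $d$. After an invertible $k$-linear change of $f_1,\ldots,f_n$, there are an integer $0\leq m\leq n$ and points $\xi_1,\ldots,\xi_m\in k^\nu$ with the following properties.
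\begin{enumerate}
\item The forms $f_{m+1},\ldots,f_n$ are algebraically independent over
\[
A_0=k[f_1,\ldots,f_m,g_1,\ldots,g_s].
\]
\item Let $A'$ be the algebra generated by $g_1,\ldots,g_s$ and by the Taylor components of degrees $1,\ldots,d-1$ of $f_1,\ldots,f_m,g_1,\ldots,g_s$ at $\xi_1,\ldots,\xi_m$. Then $A_0^q\subseteq A'$ for some $q$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\widetilde V\subseteq k^n\times k^s$ be the closure of the image of the map given by all the $f_i$ and $g_j$. We identify $w\in k^n$ with $(w,0)$. The set
\[
W=\{w\in k^n\mid \widetilde V+\lambda w\subseteq \widetilde V\text{ for all }\lambda\in k\}
\]
is a linear subspace, and we may assume that it is spanned by the last $n-m$ coordinate vectors. Then $\widetilde V=V\times W$, where $V\subseteq k^m\times k^s$ is the closure of the image of
\[
\Phi=(f_1,\ldots,f_m,g_1,\ldots,g_s).
\]
Passing to coordinate rings gives (1). If $m=0$ there is nothing more to prove, so assume $m>0$. Let $J$ be the ideal of $V$. By the choice of $W$,
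\begin{equation} \label{eq no line}
\text{for every } 0\neq w\in k^m \text{ there are } v\in V \text{ and } \lambda\in k \text{ with } v+\lambda w\notin V .
\end{equation}
Put $f=(f_1,\ldots,f_m)$. For $\xi\in k^\nu$ and a new variable $t$ we have
\begin{equation} \label{eq taylor}
\Phi(\xi+ty)=\Phi(\xi)+\sum_{j=1}^{d-1}t^j\,\Phi_{\xi,j}(y)+t^d\,(f(y),0),
\end{equation}
where the entries of $\Phi_{\xi,j}$ are the Taylor components of degree $j$ at $\xi$. Moreover, $P(\Phi(\xi+ty))=0$ in $T[t]$ for all $P\in J$.

\smallskip
\emph{Characteristic zero.} For $P\in J$ and $\xi\in k^\nu$ consider the linear functional $w\mapsto(\partial_wP)(\Phi(\xi))$ on $k^m$, where $\partial_w$ is the derivative in the direction $w$. If all these functionals vanish at $w$, then $\partial_wJ\subseteq J$. Taylor's formula then shows that $V$ is stable under translation by multiples of $w$, and $w=0$ by \eqref{eq no line}. We can therefore choose pairs $(P_1,\xi_1),\ldots,(P_m,\xi_m)$ whose functionals form a basis of the dual of $k^m$. By \eqref{eq taylor}, the vanishing of the coefficient of $t^d$ in $P_i(\Phi(\xi_i+ty))$ gives
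\[
\sum_{l=1}^m(\partial_lP_i)(\Phi(\xi_i))\,f_l\in A'\qquad\text{for } i=1,\ldots,m .
\]
The matrix of scalar coefficients is invertible, so $f_1,\ldots,f_m\in A'$.

\smallskip
\emph{Positive characteristic.} Call $w\in k^m$ \emph{admissible at $\xi$} if there is a polynomial map $\gamma\colon k\to V$ such that $\gamma(0)=\Phi(\xi)$ and $\gamma(t)+t^dw\in V$ for all $t\in k$. Rescaling $t$ shows that the vectors admissible at $\xi$ form a cone.

Let $Y\subseteq k^m$ be an irreducible closed set of positive dimension. We claim that, for general $\xi$, the vectors of $Y$ which are admissible at $\xi$ lie in a proper closed subset of $Y$. Since $Y$ contains a non-zero vector, by \eqref{eq no line} there is $P\in J$ such that, in the expansion
\[
P(v+\lambda w)=\sum_i\lambda^iP_i(v,w),
\]
some $P_i$ is not identically zero on $V\times Y$. Let $j$ be the least such index. The image of $\Phi$ is dense in $V$, so for general $\xi$ the function $P_j(\Phi(\xi),-)$ is not identically zero on $Y$. If $w\in Y$ is admissible at $\xi$, with curve $\gamma$, then in $k[t]$ we have
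\[
0=P(\gamma(t)+t^dw)=\sum_{i\geq j}t^{di}P_i(\gamma(t),w).
\]
Dividing by $t^{dj}$ and setting $t=0$ gives $P_j(\Phi(\xi),w)=0$. This proves the claim.

We choose the points one at a time. Let $Y_i$ be the closure of the set of vectors which are admissible at each of $\xi_1,\ldots,\xi_i$, so that $Y_0=k^m$. If the cone $Y_i$ is not $\{0\}$, we apply the claim to its irreducible components and find $\xi_{i+1}$ with $\dim Y_{i+1}<\dim Y_i$. Otherwise we choose $\xi_{i+1}$ arbitrarily. In this way $Y_m=\{0\}$.

Now let $A''=A'[f_1,\ldots,f_m]$. For $\xi=\xi_i$, the coefficients of the powers of $t$ in \eqref{eq taylor} have entries in $A''$. Applying a $k$-algebra map $\chi\colon A''\to k$ to them gives a polynomial curve $\gamma_{\chi,i}$ with $\gamma_{\chi,i}(0)=\Phi(\xi_i)$. This curve lies in $V$, because the identities $P(\Phi(\xi_i+ty))=0$ hold in $A''[t]$. If $\chi$ and $\chi'$ agree on $A'$, then
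\[
\gamma_{\chi',i}(t)=\gamma_{\chi,i}(t)+t^dw,\qquad\text{where } w=\chi'(f)-\chi(f).
\]
So $w$ is admissible at every $\xi_i$. Hence $w=0$ and $\chi=\chi'$. Lemma \ref{lemma radicial} now gives (2).
\end{proof}

We allow more generators in low degrees than Theorem \ref{THM D} does, since this is what the applications require.

\begin{theorem} \label{thm factor}
Let $a\geq2$ and $d\geq1$ be integers. Let $A\subseteq T$ be a subalgebra generated by forms of degrees $1,\ldots,d$, of which at most $a^{d-j+1}$ have degree $j$, for each $j$. Then there are a polynomial ring $R$ over $k$ with
\[
\dim R\leq(3a)^{2^{d-1}}-2a
\]
and, for some $q$, maps of $k$-algebras $A\to R\to T^{1/q}$ whose composition is the inclusion.
\end{theorem}
\begin{proof}
We use induction on $d$. If $d=1$, then $A$ is itself a polynomial ring in at most $a$ variables.

Let $d\geq2$, and apply Proposition \ref{prop lower degree} to the generators of $A$. Here $m\leq n\leq a$. A generator of $A'$ of degree $j\leq d-1$ is either a generator of $A$ of degree $j$, or a Taylor component of a generator of larger degree at one of the $m$ points. The number of these is at most
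\[
a^{d-j+1}+a\,(a+a^2+\cdots+a^{d-j})\leq3a^{d-j+1}\leq(3a^2)^{d-j}.
\]
So $A'$ satisfies the hypothesis with $(3a^2,d-1)$ in place of $(a,d)$. By induction, the inclusion of $A'$ in some $T^{1/q'}$ factors through a polynomial ring $R'$ with
\[
\dim R'\leq(9a^2)^{2^{d-2}}-6a^2=(3a)^{2^{d-1}}-6a^2 .
\]
Choose $q''$ with $A_0^{q''}\subseteq A'$, and set $q=q'q''$. Taking roots gives a factorization
\[
A_0\subseteq(A')^{1/q''}\longrightarrow(R')^{1/q''}\longrightarrow T^{1/q}
\]
of the inclusion. Let $R=(R')^{1/q''}[z_{m+1},\ldots,z_n]$. Since $A$ is a polynomial ring over $A_0$ in $f_{m+1},\ldots,f_n$, the factorization extends to $A\to R\to T^{1/q}$ by $f_i\mapsto z_i\mapsto f_i$. Finally, $\dim R\leq\dim R'+a\leq(3a)^{2^{d-1}}-2a$.
\end{proof}

\section{Uniform upper bounds} \label{Section upper}

Theorems \ref{THM A} and \ref{THM B} follow from a single criterion, for which we fix some notation. Assume that $k$ is algebraically closed and that $2\leq b<N$. Write
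\[
S=T[\mathbf x],\qquad\text{where }\mathbf x=x_1,\ldots,x_b\text{ and }T=k[x_{b+1},\ldots,x_N].
\]
Let $M$ be a graded $S$-module presented by a homogeneous matrix $\varphi$ with at most $b$ non-zero entries, all of degree at most $D$. View these entries as polynomials in $\mathbf x$, and let $A\subseteq T$ be the graded subalgebra generated by their coefficients.

For an $A$-algebra $E$, let $M_E$ and $Z_E$ be the cokernel and the kernel of $\varphi$ over $E[\mathbf x]$. Thus $M_E=M_A\otimes_AE$ and $M_T=M$. A free resolution of $M_A$ over $A[\mathbf x]$ is also a free resolution over $A$. Choosing one that begins with $\varphi$, we obtain an isomorphism of graded $S$-modules
\begin{equation} \label{eq theta}
\Theta:=\Tor_1^A(M_A,T)\cong Z_T/SZ_A .
\end{equation}

\begin{proposition} \label{prop criterion}
With the notation above, let $B=(3b)^{2^{D-1}}$. If $\Theta_\p=0$ for every $\p\in\Ass(M)$ of height at most $B$, then $\pd(M)\leq B$.
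\end{proposition}
\begin{proof}
An entry of degree $e\leq D$ has at most $b^{e-j}\leq b^{D-j}$ coefficients of degree $j$. So $A$ satisfies the hypothesis of Theorem \ref{thm factor} with $a=b$ and $d=D$. We obtain a factorization of the inclusion
\[
A\longrightarrow R=k[z_1,\ldots,z_\ell]\stackrel{\rho}{\longrightarrow}T':=T^{1/q},\qquad\text{with }\ell+b\leq B.
\]
The ring $S'=T'[\mathbf x]$ is a polynomial ring which is finite and free over $S$. Set $M'=M\otimes_SS'=M_{T'}$.

By Hilbert's syzygy theorem, $M_R$ has a resolution $F_\bullet$ of length at most $\ell+b$ by finitely generated projective $R[\mathbf x]$-modules. Then $F_\bullet\otimes_RT'$ is a complex of finitely generated projective $S'$-modules. We denote its homology by $H_i$, so that $H_0=M'$. It is enough to show that $H_i=0$ for all $i>0$, because then $\pd_S(M)=\pd_{S'}(M')\leq B$.

We first make two observations. As in \eqref{eq theta}, we have $H_1\cong Z_{T'}/S'\rho(Z_R)$. Here $Z_{T'}=Z_T\otimes_SS'$ by flatness, and $\rho(Z_R)$ contains $Z_A$. Hence
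\begin{equation} \label{eq quotient}
H_1\text{ is a quotient of }\Theta\otimes_SS'.
\end{equation}
Next, let $U=R[\mathbf x]\otimes_kT'=S'[z_1,\ldots,z_\ell]$ and $L=M_R\otimes_kT'$. The elements $w_i=z_i-\rho(z_i)$ form a regular sequence $\mathbf w$ in $U$, with $U/(\mathbf w)=S'$. Since $F_\bullet\otimes_kT'$ is a projective resolution of $L$ over $U$, we get
\begin{equation} \label{eq koszul}
H_i\cong\Tor_i^U(L,S')\cong H_i(\mathbf w;L).
\end{equation}

Suppose that $H_i\neq0$ for some $i>0$, and let $\q\subseteq S'$ be a minimal element of $\bigcup_{i>0}\Supp(H_i)$. By \eqref{eq koszul} and Lemma \ref{lemma EHV}, applied after localizing $U$ at the preimage of $\q$, some associated prime of $M'$ contained in $\q$ lies in $\Supp(H_1)$. By minimality this prime is $\q$. Thus $\q\in\Ass(M')$ and $(H_1)_\q\neq0$. Moreover, the modules $(H_i)_\q$ have finite length for $i>0$, so Lemma \ref{lemma acyclic} gives $\height(\q)<\ell+b\leq B$.

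Since $S'$ is finite and free over $S$, the prime $\p=\q\cap S$ is associated to $M$ and has the same height as $\q$. By hypothesis $\Theta_\p=0$. Then $(H_1)_\q=0$ by \eqref{eq quotient}, a contradiction.
\end{proof}

We can now answer Huneke's question. As in \cite{CDS}, the degree bound enters through a truncated initial ideal.

\begin{theorem} \label{thm huneke}
Let $k$ be any field, and let $I\subseteq S$ be generated by $\mu$ forms of degree at most $D$. If $t_2(S/I)\leq C$, then
\[
\pd(S/I)\leq\mu^{2^{C+D}}.
\]
\end{theorem}
\begin{proof}
The case $\mu=1$ is clear, so assume that $\mu\geq2$. We may also assume that $k$ is algebraically closed. Let $b=C\mu^{2^{C-1}}$. Then $3b\leq\mu^{2^{C+1}}$, so it suffices to prove that $\pd(S/I)\leq(3b)^{2^{D-1}}$. This is clear if $N\leq b$, so assume that $N>b$.

Fix a monomial order. By Remark \ref{rem groebner}, the minimal generators of $\IN(I)$ of degree at most $C$ involve at most $b$ variables. After renumbering, these are among $\mathbf x=x_1,\ldots,x_b$. We use the notation of Proposition \ref{prop criterion}, with $M=S/I$ and with $\varphi$ a row of minimal generators of $I$.

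Let $G$ be the graded free $A$-module whose basis is the set of monomials in $\mathbf x$ which do not belong to $\IN(I)$, and let $\pi\colon G\to M_A$ be the natural map. A monomial of $S$ of degree at most $C$ belongs to $\IN(I)$ if and only if its part in the variables $\mathbf x$ does. Therefore
\[
\pi\otimes_AT\colon G\otimes_AT\longrightarrow M
\]
is bijective in degrees at most $C$.

The same is true of $\pi$. It is injective in those degrees because $G\subseteq G\otimes_AT$. The module $\coker(\pi)\otimes_Ak=\coker(\pi\otimes_AT)\otimes_Tk$ vanishes in degrees at most $C$, and so does $\coker(\pi)$ by the graded Nakayama lemma.

The kernel and the cokernel of $\pi$ are thus concentrated in degrees greater than $C$, and so are all their $\Tor$ modules with $T$ over $A$. Since $G$ is free, it follows that $\Theta_j=0$ for $j\leq C$. On the other hand, $Z_T$ is the module of syzygies of $I$, which is generated in degrees at most $C$. By \eqref{eq theta}, so is $\Theta$. Hence $\Theta=0$, and Proposition \ref{prop criterion} applies.
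\end{proof}

We turn to our second main result. It says that a sufficiently long gap in the heights of the associated primes bounds the projective dimension.

\begin{theorem} \label{thm gap}
Let $k$ be any field and $b\geq2$ an integer. Let $M$ be a graded $S$-module presented by a homogeneous matrix with at most $b$ non-zero entries, all of degree at most $D$. Assume that no $\p\in\Ass(M)$ satisfies $b<\height(\p)\leq(3b)^{2^{D-1}}$. Then
\[
\pd(M)\leq(3b)^{2^{D-1}}.
\]
\end{theorem}
\begin{proof}
We may assume that $k$ is algebraically closed and that $N>b$. If $\p$ is a prime of height at most $b$, then $\dim(S/\p)\geq N-b$. By Noether normalization, $N-b$ general linear forms are algebraically independent modulo $\p$. After a general change of coordinates, we therefore have $\p\cap T=0$ for each of the finitely many $\p\in\Ass(M)$ of height at most $b$.

The ring $A$ is a domain. If $K$ is its fraction field, then
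\[
\Theta\otimes_AK=\Tor_1^K(M_A\otimes_AK,\,T\otimes_AK)=0 .
\]
Hence $\Theta_\p=0$ whenever $\p\cap A=0$. By our assumption this covers every associated prime of height at most $(3b)^{2^{D-1}}$, and we conclude by Proposition \ref{prop criterion}.
\end{proof}

\begin{corollary} \label{cor radical}
Let $I\subseteq S$ be generated by $\mu$ forms of degree at most $D$. Assume that $I$ has no embedded primes, except possibly $(x_1,\ldots,x_N)$. Then
\[
\pd(S/I)\leq(3\mu)^{2^{D-1}}.
\]
In particular, if $N>(3\mu)^{2^{D-1}}$, then $I$ is saturated.
\end{corollary}
\begin{proof}
We may assume that $\mu\geq2$ and $N>(3\mu)^{2^{D-1}}$. By Krull's theorem, every associated prime of $S/I$ has height at most $\mu$ or equal to $N$. So Theorem \ref{thm gap} applies with $b=\mu$. The last statement follows from the Auslander-Buchsbaum formula.
\end{proof}

\begin{remark}
Homogeneity is not essential here. If the entries of $\varphi$ are arbitrary polynomials of degree at most $D$, let $A$ be generated by the homogeneous components of their coefficients. At most $b(b+1)^{D-j}$ of these have degree $j$, so Theorem \ref{thm factor} applies with $a=b+1$. The proofs of Proposition \ref{prop criterion} and Theorem \ref{thm gap} then go through with $(3b+3)^{2^{D-1}}$ in place of $(3b)^{2^{D-1}}$. In particular, $\pd(S/I)\leq(3\mu+3)^{2^{D-1}}$ for every radical ideal $I$ generated by $\mu$ polynomials of degree at most $D$.
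\end{remark}

For an arbitrary ideal, the number of embedded primes controls the degree of the polynomial bound.

\begin{corollary} \label{cor embedded}
Let $I\subseteq S$ be generated by $\mu\geq2$ forms of degree at most $D$, where $D\geq2$. If the heights of the embedded primes of $I$ take at most $e$ distinct values, then
\[
\pd(S/I)\leq(9\mu)^{2^{(D-1)(e+1)}}.
\]
\end{corollary}
\begin{proof}
Let $b_0=\mu$ and $b_{i+1}=(3b_i)^{2^{D-1}}$. The minimal primes have height at most $b_0$. So one of the $e+1$ intervals $(b_i,b_{i+1}]$, for $0\leq i\leq e$, contains the height of no associated prime. Theorem \ref{thm gap} gives $\pd(S/I)\leq b_{e+1}$. To conclude, note that $9b_{i+1}\leq(9b_i)^{2^{D-1}}$.
\end{proof}

Any single differential of a resolution, other than the first, also gives a polynomial bound on its length.

\begin{corollary}
Let $M$ be a finitely generated graded $S$-module, and let $i\geq2$ and $b\geq 2$. If the differential $\partial_i\colon F_i\to F_{i-1}$ of a graded free resolution of $M$ has at most $b$ non-zero entries, all of degree at most $D$, then $\pd(M)\leq i-1+(3b)^{2^{D-1}}$.
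\end{corollary}
\begin{proof}
The module $\coker(\partial_i)$ embeds in $F_{i-2}$, so it has no non-zero associated prime. Apply Theorem \ref{thm gap} to it.
\end{proof}

For unmixed radical ideals, \cite[Theorem 3.4]{CDS} bounds the projective dimension in terms of the height and of a degree taken from the end of the resolution. We can replace the latter with the degree of the generators.

\begin{corollary} \label{cor height}
Let $I\subseteq S$ be an unmixed radical ideal of height $h$, generated by forms of degree at most $D$. Then $\pd(S/I)\leq h^{2^{2D+1}}$.
\end{corollary}
\begin{proof}
If $h\leq1$, then $I$ is principal. Let $h\geq2$. By \cite[Theorem 4.2 and Proposition 4.7]{CDSprime}, as used in the proof of \cite[Theorem 3.4]{CDS}, the number $\mu$ of minimal generators of $I$ of degree at most $D$ satisfies $\mu\leq h^{2^{D+2}-3}$. So $3\mu\leq h^{2^{D+2}}$, and we apply Corollary \ref{cor radical}.
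\end{proof}

\begin{corollary} \label{cor reg}
Let $I\subseteq S$ be generated by $\mu\geq2$ forms of degree at most $D$. Then
\[
\reg(I)\leq(2D)^{2^{B-2}},
\]
where one can take $B=\mu^{2^{C+D}}$ if $t_2(S/I)\leq C$, and $B=(3\mu)^{2^{D-1}}$ if $I$ has no embedded primes.
\end{corollary}
\begin{proof}
Extend $k$ to an infinite field and reduce modulo a maximal $S/I$-regular sequence of linear forms. This preserves the regularity and leaves $\pd(S/I)\leq B$ variables. An ideal generated in degree at most $D$ in at most $B$ variables has regularity at most $(2D)^{2^{B-2}}$ by \cite{CS}.
\end{proof}

\section{Lower bounds}

In this section $k$ is any field. We will compress the first steps of a resolution, lowering their ranks to their square roots at the price of a bounded increase in the degrees. Using an Artinian algebra to pack many forms into one goes back to the examples in \cite{Mc,BMNSSS}. We combine this with a pushout argument of the kind used in \cite{AB}.

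\begin{definition}
A graded module $M$ over a standard graded polynomial ring has \emph{size $(r,w)$} if there is an exact sequence $F_2\to F_1\to F_0\to M\to0$ in which each $F_i$ is graded free of rank at most $r$, and the degrees of the basis elements of $F_0\oplus F_1\oplus F_2$ lie in a set of $w$ consecutive integers.
\end{definition}

Fix $n\geq2$, and consider the algebras
\[
\Lambda=\frac{k[u_1,\ldots,u_n]}{(u_iu_j,\ u_i^2-u_j^2\mid i<j)},\qquad\overline\Lambda=\frac{k[u_1,\ldots,u_n]}{(u_1,\ldots,u_n)^2}.
\]
The algebra $\Lambda$ is Gorenstein with Hilbert function $1,n,1$, and $\overline\Lambda$ is a quotient of it. For $\kappa,\lambda\geq0$ set
\[
\Lambda_\kappa=\Lambda^{\otimes\kappa},\qquad\Gamma_{\kappa,\lambda}=\Lambda_\kappa\otimes\overline\Lambda^{\otimes\lambda},
\]
where all tensor products are over $k$. Then $\Lambda_\kappa$ is Gorenstein, with socle degree $2\kappa$ and length $(n+2)^\kappa$, and $\Gamma_{\kappa,\lambda}$ is a quotient of $\Lambda_{\kappa+\lambda}$. We regard a $\Lambda_\kappa$-module as a $\Lambda_{\kappa+\lambda}$-module on which the new variables act as zero. As before, $T$ is a standard graded polynomial ring over $k$.

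\begin{lemma} \label{lemma embed}
Let $Q$ be a graded $\Lambda_\kappa\otimes T$-module which is free over $T$ of rank at most $n^\lambda$, with a basis in degrees between $\alpha$ and $\omega$. Then there is a graded embedding of $\Lambda_{\kappa+\lambda}\otimes T$-modules
\[
Q\longrightarrow Y=\bigoplus_{j=\alpha}^{\omega}(\Gamma_{\kappa,\lambda}\otimes T)[2\kappa+\lambda-j]
\]
which splits over $T$. The module $Y$ is free over $T$ of rank at most $(\omega-\alpha+1)(n+2)^{\kappa+\lambda}$, with a basis in degrees between $\alpha-2\kappa-\lambda$ and $\omega$.
\end{lemma}
\begin{proof}
Let $\Lambda_\kappa$ act on $\Hom_k(\Lambda_\kappa,Q)$ through the first argument, and let $T$ act through the second. The map $Q\to\Hom_k(\Lambda_\kappa,Q)$ which sends $\eta$ to $(c\mapsto c\eta)$ is $\Lambda_\kappa\otimes T$-linear, and evaluation at $1$ splits it over $T$. Since $\Lambda_\kappa$ is Gorenstein,
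\[
\Hom_k(\Lambda_\kappa,Q)\cong\bigoplus_{j=\alpha}^\omega\Lambda_\kappa[2\kappa]\otimes k[-j]^{r_j}\otimes T,
\]
where $r_j\leq n^\lambda$ is the number of basis elements of $Q$ of degree $j$. The top component of $\overline\Lambda^{\otimes\lambda}$ has degree $\lambda$ and dimension $n^\lambda$, and it is annihilated by the new variables. So $k[-j]^{r_j}$ embeds as a submodule of $\overline\Lambda^{\otimes\lambda}[\lambda-j]$. Composing the two embeddings proves the first assertion. The second is immediate.
\end{proof}

\begin{proposition} \label{prop compress}
Fix $w\geq1$, and let $n$ be sufficiently large in terms of $w$. If $M$ is a graded $T$-module of size $(n^{10},w)$, then there are a standard graded polynomial ring $S\supseteq T$ and a graded $S$-module $M'$ of size $(n^5,w+105)$ with $\pd_S(M')\geq\pd_T(M)$.
\end{proposition}
\begin{proof}
Let $G_2\to G_1\to G_0\to M\to0$ be a sequence as in the definition of size, with bases in degrees between $\alpha$ and $\omega=\alpha+w-1$. We replace its terms one at a time, from left to right.

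First apply Lemma \ref{lemma embed} with $(\kappa,\lambda)=(0,10)$ to obtain an embedding $G_2\to Y_2$. Let $Q_1$ be the pushout of $Y_2\leftarrow G_2\to G_1$ in the category of graded $\Lambda_{10}\otimes T$-modules. The zero map on $Y_2$ and the given map on $G_1$ induce a map $Q_1\to G_0$. The complex
\[
Y_2\longrightarrow Q_1\longrightarrow G_0
\]
contains $G_\bullet$, and the quotient is the identity map of $Y_2/G_2$, placed in homological degrees $2$ and $1$. So this complex is exact at $Q_1$ and has cokernel $M$. As a $T$-module, $Q_1\cong G_1\oplus Y_2/G_2$. It is therefore free, with a basis in degrees between $\alpha-10$ and $\omega$, and its rank is at most $n^{10}+w(n+2)^{10}\leq n^{11}$.

Next apply the lemma with $(\kappa,\lambda)=(10,11)$ to obtain $Q_1\to Y_1$, and let $Q_0$ be the pushout of $Y_1\leftarrow Q_1\to G_0$ over $\Lambda_{21}\otimes T$. In the same way, the complex
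\[
Y_2\longrightarrow Y_1\longrightarrow Q_0
\]
is exact at $Y_1$ and has cokernel $M$. The $T$-module $Q_0\cong G_0\oplus Y_1/Q_1$ is free, with a basis in degrees between $\alpha-41$ and $\omega$, and its rank is at most $n^{10}+(w+10)(n+2)^{21}\leq n^{22}$.

Finally apply the lemma with $(\kappa,\lambda)=(21,22)$ to obtain $Q_0\to Y_0$. This gives an exact sequence of graded $\Lambda_{43}\otimes T$-modules
\[
Y_2\longrightarrow Y_1\longrightarrow Y_0\longrightarrow M'\longrightarrow0,
\]
where $M'\cong M\oplus Y_0/Q_0$ as a $T$-module. Let $S$ be the polynomial ring over $T$ in the $43n$ variables of $\Lambda_{43}$. Since $S$ is free over $T$, we have $\pd_S(M')\geq\pd_T(M')\geq\pd_T(M)$.

It remains to estimate the size of $M'$. Each $Y_i$ is a direct sum of at most $w+41$ shifted cyclic modules $\Gamma_{\kappa,\lambda}\otimes T$, whose generators have degrees between $\alpha-105$ and $\omega-10$. The defining ideal of $\Lambda$ has an initial ideal generated by $u_n^3$ and by the quadratic monomials other than $u_n^2$. Hence the defining ideal of $\Gamma_{\kappa,\lambda}\otimes T$ in $S$ has an initial ideal generated by monomials of degree at most $3$, with at most $n^2$ generators in each of the $43$ blocks of variables. By Remark \ref{rem taylor}, the terms in homological degrees $0,1,2$ of its minimal resolution have rank at most $43^2n^4$, and their bases lie in degrees between $0$ and $6$.

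Remark \ref{rem cone} now gives a resolution of $M'$ whose terms in homological degrees $0,1,2$ have rank at most $3(w+41)43^2n^4\leq n^5$, with bases in degrees between $\alpha-105$ and $\omega$.
\end{proof}

To pass to prime ideals we use the Rees-like algebras of McCullough and Peeva \cite[Theorem 1.6]{McP}. Given a homogeneous ideal $I\subseteq S$ minimally generated by $m\geq2$ forms, they construct a homogeneous prime ideal $P$ in a standard graded polynomial ring $\widetilde S$ over $k$ with
\[
\pd(\widetilde S/P)=\pd(S/I)+m-1 .
\]
The ideal $P$ is generated by $\binom{m+1}2+\beta_2(S/I)$ forms, all of degree at most
\[
\max\{2t_1(S/I)+2,\ t_2(S/I)+1\}.
\]

\begin{theorem} \label{thm lower}
Let $D\geq2$, and let $\mu$ be sufficiently large in terms of $D$. There are homogeneous ideals $I\subseteq S$ and $P\subseteq\widetilde S$ in standard graded polynomial rings over $k$, each generated by at most $\mu$ forms of degree at most $D$, such that $t_2(S/I)\leq D$, the ideal $P$ is prime, and
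\[
\pd(\widetilde S/P)\geq\pd(S/I)\geq\mu^{2^{D/210-6}}.
\]
\end{theorem}
\begin{proof}
If $D<220$, then the ideal generated by $\mu$ variables serves as both $I$ and $P$. Assume that $D\geq220$, and set
\[
j=\left\lfloor\frac{D-10}{210}\right\rfloor,\qquad w=105j+3,\qquad n=\lfloor\mu^{1/21}\rfloor,\qquad r=n^5,\qquad n_i=n^{2^i}.
\]
Note that $2w+4\leq D$ and $n_i^5=n_{i-1}^{10}$.

The residue field of a polynomial ring in $n_j^2$ variables has size $(n_j^5,3)$ and projective dimension $n_j^2$. Starting from it, apply Proposition \ref{prop compress} successively with parameters $n_{j-1},\ldots,n_0=n$. This is allowed because $n$ is large in terms of $D$. We obtain a graded module $M$ of size $(r,w)$ over a polynomial ring $T$, with $\pd_T(M)\geq n^{2^{j+1}}$.

We now turn $M$ into a cyclic module. Let $G_2\to G_1\to G_0\to M\to0$ be a sequence as in the definition of size, shifted so that the bases lie in degrees between $1$ and $w$. Let $d_1,\ldots,d_s$, with $s\leq r$, be the degrees of the basis elements of $G_0$. Set
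\[
S=T[z_1,\ldots,z_s],\qquad Y=S\big/\big((z_iz_l\mid i<l)+(z_1^{d_1+1},\ldots,z_s^{d_s+1})\big),
\]
and let the $z_i$ act as zero on $G_\bullet$. Sending the $i$-th basis element of $G_0$ to $z_i^{d_i}$ defines a graded $S$-linear embedding $G_0\to Y$, which splits over $T$. We obtain an exact sequence
\[
G_2\longrightarrow G_1\longrightarrow Y\longrightarrow S/I\longrightarrow0
\]
for a homogeneous ideal $I$, and $M$ is a direct summand of $S/I$ over $T$. Hence $\pd(S/I)\geq n^{2^{j+1}}$.

Resolve $Y$ by the Taylor complex, and resolve $G_1$ and $G_2$ by Koszul complexes on $z_1,\ldots,z_s$. Remark \ref{rem cone} gives
\[
\beta_1(S/I)\leq\binom{r+1}2+r\leq r^2,\qquad\beta_2(S/I)\leq\binom{r^2}2+r^2+r\leq r^4,
\]
as well as $t_1(S/I)\leq w+1$ and $t_2(S/I)\leq2w+2\leq D$. The prime ideal $P$ associated to $I$ by McCullough and Peeva is then generated by at most $2r^4\leq n^{21}\leq\mu$ forms of degree at most $2w+4\leq D$, and $\pd(\widetilde S/P)\geq\pd(S/I)$.

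For large $\mu$ we have $n\geq\mu^{1/32}$. Since $j\geq D/210-2$, we conclude that
\[
\pd(S/I)\geq n^{2^{j+1}}\geq\mu^{2^{j-4}}\geq\mu^{2^{D/210-6}}.\qedhere
\]
\end{proof}

\end{document}
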